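\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Conve}{Convention}
\newtheorem{Ques}{Question}

\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Ld}{\operatorname{Ld}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{On group algebras with constant isoperimetric profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite two-generated torsion group whose group
algebra, over any field, has the isoperimetric profile of the polynomial
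ring in one variable. Hence Gromov's theorem on polynomial growth has no
analogue for the profile of a group algebra, even modulo locally finite
normal subgroups. The analogue does hold for elementary amenable groups
and for linear groups.
\end{abstract}

\keywords{Isoperimetric profile, group algebra, lower transcendence
degree, torsion group, Dehn filling}

\maketitle

\section*{Introduction}

The isoperimetric problem in a group has a linear version, in which
finite sets are replaced by finite dimensional subspaces of the group
algebra. It was studied by Gromov in \cite{gromov} and by Bartholdi in
\cite{bartholdi}. A closely related invariant had been defined by Zhang
in \cite{zhang}.

\begin{Def}
Let $A$ be an infinite dimensional algebra over a field $K$, and let $V$
be a \textit{frame} of $A$, i.e.\ a finite dimensional generating
subspace containing $1$. We write $|W|$ for the dimension of a subspace
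$W$, and $\partial_V(W):=VW/W$ for its \textit{boundary}. The
\textit{isoperimetric profile} and the \textit{F\o lner function} of $A$
are
$$
I_*(n;A,V):=\min_{|W|=n}|\partial_V(W)|,\qquad
F_*(n;A,V):=\inf\bigl\{|W| : W\neq 0,\ |\partial_V(W)|\leq |W|/n\bigr\}.
$$
When $I_*$ never vanishes, the \textit{lower transcendence degree}
$\Ld A$ is the supremum of the numbers $d>0$ for which
$I_*(n;A,V)/n^{1-1/d}$ is bounded away from zero.
\end{Def}

For sets, the groups with small profile are known. By the inequality of
Coulhon and Saloff-Coste \cite{csc} and the theorem on polynomial growth
\cite{gromovpoly}, a finitely generated group has polynomially bounded
F\o lner function exactly when it is virtually nilpotent. The same
holds for the algebra of a left orderable group, because in that case
the two profiles are equivalent \cite{gromov}. From this equivalence
D'Adderio \cite{dadderio} deduced that $\Ld KG=GK\dim KG$ for ordered
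groups and semigroups.

Torsion changes the picture. The algebra $KG$ is amenable if and only if
$G$ is \cite{bartholdi,bartholdihopf}, but its F\o lner subspaces can be
far smaller than the F\o lner sets of $G$. For instance the algebra of
the lamplighter group has linear F\o lner function \cite{bartholdi}
(see also \cite{gromov}), because a locally finite normal subgroup can
be averaged out. This leads to the following problem.

\medskip
\noindent\textit{Let $G$ be a finitely generated group such that $KG$ has
polynomially bounded F\o lner function. Is $G$ an extension of a locally
finite group by a virtually nilpotent group?}
\medskip

All the earlier examples that we know of are of this form, and to our
knowledge the problem was open even for algebras with bounded profile.
Our main result is a negative answer, with the smallest profile that an
infinite group can have.

\begin{Main}\label{thmA}
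There is an infinite residually finite torsion group $G=\langle
a,b\rangle$ such that, for every field $K$,
$$
I_*(n;KG,K+Ka+Kb)=1\qquad\text{for all } n\geq 1.
$$
In particular $F_*(n;KG,K+Ka+Kb)=n$ and $\Ld KG=1$. The same equalities
hold for every infinite quotient of $G$.
\end{Main}

\begin{Rem}
Every infinite finitely generated group has a just infinite quotient,
and such a quotient has no nontrivial locally finite normal subgroup. So
there are groups with $I_*=1$ in which no normal subgroup is available
for averaging. The groups of Theorem \ref{thmA} are amenable and, being
infinite finitely generated torsion groups, they are not elementary
amenable \cite{chou}. By \cite{csc,gromovpoly,dries}, the boundary of any
\textit{set} of $n$ elements in one of them has at least $n^{1-o(1)}$
elements.
\end{Rem}

In the classical classes of groups the answer is positive.

\begin{Main}\label{thmB}
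Let $G$ be an infinite finitely generated group which is elementary
amenable or linear, and let $K$ be a field. The following are
equivalent:
\begin{itemize}
\item[(i)] $\Ld KG<\infty$;
\item[(ii)] the F\o lner function of $KG$ is polynomially bounded;
\item[(iii)] $G$ has a locally finite normal subgroup $N$ with $G/N$
virtually nilpotent.
\end{itemize}
In this case $F_*(n;KG,V)$ lies between two positive multiples of $n^d$
and $\Ld KG=d$, where $d$ is the degree of growth of $G/N$.
\end{Main}

The group of Theorem \ref{thmA} comes from a direct limit of hyperbolic
groups. Amenable limits of this kind were constructed in \cite{oos}, and
they are (locally finite)-by-cyclic. We need instead finite subgroups
which miss having finite index by a single edge of a coset diagram. We
obtain them with the method of Agol, Groves and Manning
\cite{agm09,agol}, who make a quasiconvex subgroup finite by a sequence
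of Dehn fillings. The difficulty is that a filling destroys most coset
diagrams, while we need one of every size. We deal with it by keeping,
through all the fillings, a place at which diagrams can be joined by
exchanging two edges. This operation is a variant of Higman's
composition of coset diagrams along handles (see \cite{conder}).

There are four sections.
\begin{itemize}
\item The first one reduces Theorem \ref{thmA} to a statement about
finite subgroups.
\item The second one states the results on hyperbolic groups that we
quote, and draws some consequences from them.
\item The third one contains the construction, and the proof of Theorem
\ref{thmA}.
\item The fourth one compares the profile with the growth of orderable
sections, and proves Theorem \ref{thmB}.
\end{itemize}

\section{Definitions and basic properties}

Throughout the paper $K$ is an arbitrary field, and $|X|$ also denotes
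the cardinality of a set $X$.

\subsection{Subspaces from finite subgroups}

If $G$ is infinite, $KG$ has no nonzero finite dimensional left ideal,
since the support of such an ideal would be a finite invariant set.
Therefore
\begin{equation}\label{positive}
I_*(n;KG,V)\geq 1
\end{equation}
for all $n\geq1$ and all frames $V$. Our upper bounds come from the
following observation, which is the one behind the lamplighter example
of \cite{bartholdi}.

\begin{Lem}\label{average}
Let $H$ be a finite subgroup of $G$, let $S\subset G$ and $\Omega\subset
G/H$ be finite sets, and let $V=K+KS$. Then $KG$ has a subspace $W$ with
$|W|=|\Omega|$ and $|\partial_V(W)|=|S\Omega\setminus\Omega|$.
\end{Lem}

\begin{proof}
The elements $\sum_{g\in x}g$, for $x\in G/H$, are linearly independent,
and $G$ permutes them as it permutes $G/H$. Let $W$ be spanned by those
with $x\in\Omega$.
\end{proof}

\subsection{Coset diagrams}

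Let $F$ be the free group on $a$ and $b$.

\begin{Conve}
We identify a left $F$-set $X$ with the labelled graph which has an edge
from $x$ to $sx$, with label $s$, for each $x\in X$ and $s\in\{a,b\}$.
Labels of paths are written from right to left, so that the path with
label $w$ which starts at $x$ ends at $wx$. A path is determined by its
label and by its position at any one time. Maps between labelled graphs
preserve labels and orientations.
\end{Conve}

Let $G$ be a quotient of $F$ and let $Y$ be a connected labelled graph
with a base vertex. We denote by $G(Y)$ the subgroup of $G$ represented
by the labels of the closed paths at that vertex. Changing the base
vertex replaces $G(Y)$ by a conjugate. We write $Y-e$ for the graph $Y$
with the edge $e$ removed and all the vertices kept.

\begin{Prop}\label{criterion}
Let $G$ be an infinite quotient of $F$. Let $X$ be an $F$-set with $n$
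points, and let $e$ be an edge of $X$ with label $a$ such that $X-e$ is
connected. If $H=G(X-e)$ is finite, then there is a set $\Omega\subset
G/H$ with
$$
|\Omega|=n,\qquad b\Omega=\Omega,\qquad |a\Omega\setminus\Omega|=1.
$$
\end{Prop}

\begin{proof}
For $x\in X$ put $f(x)=wH$, where $w$ is the label of a path in $X-e$
from the base vertex to $x$. This is well defined. We have
$f(bx)=bf(x)$ for all $x$, and $f(ax)=af(x)$ unless $x$ is the origin of
$e$. Hence the function $\mu(y)=|f^{-1}(y)|$ on $G/H$ is invariant under
$b$, and
$$
\sum_{y\in G/H}\max\{0,\ \mu(a^{-1}y)-\mu(y)\}\leq 1.
$$
In terms of the finite sets $\Omega_k=\{y:\mu(y)\geq k\}$, $k\geq1$, this
says that $b\Omega_k=\Omega_k$ and
$\sum_k|a\Omega_k\setminus\Omega_k|\leq 1$. Since $G/H$ is infinite and
transitive, each nonempty $\Omega_k$ contributes at least $1$ to this
sum. So $\Omega_2$ is empty, $f$ is injective, and $\Omega=\Omega_1$ has
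the required properties.
\end{proof}

\section{Constructions in hyperbolic groups}

We use freely the basic properties of quasiconvex subgroups of
hyperbolic groups. They are finitely generated, and they include the
virtually cyclic subgroups. They are closed under conjugation,
commensurability and finite intersections. A quasiconvex subgroup of
infinite index has a limit set which is a proper closed subset of the
boundary.

\subsection{Quasiconvex subgroups}

Let $\cS$ be the class of the non-elementary hyperbolic groups which are
\textit{virtually special}, i.e.\ virtually the fundamental group of a
compact special cube complex. It contains $F$. Specialness will enter
only through Theorems \ref{separable} and \ref{filling}.

\begin{Def}
A statement holds \textit{for all deep} $U\triangleleft G$ if there is a
subgroup $U_0$ of finite index in $G$ such that it holds for each normal
subgroup $U$ of finite index in $G$ contained in $U_0$.
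\end{Def}

Finitely many statements of this kind can be imposed at the same time.

\begin{Thm}[Haglund and Wise \cite{haglund}]\label{separable}
Let $C$ be a quasiconvex subgroup of $G\in\cS$ and let $g\notin C$. Then
$g\notin CU$ for all deep $U\triangleleft G$.
\end{Thm}

In particular $G$ is residually finite, and any finite subset of $G/C$
maps injectively to the finite $G$-set $G/CU$ for all deep $U$.

\begin{Thm}[{Bowditch \cite[Proposition 1.2]{bowditchcut}}]\label{vertex}
If a hyperbolic group is an amalgam $A_1*_CA_2$ with $C$ quasiconvex,
then $A_1$ and $A_2$ are quasiconvex.
\end{Thm}

\begin{Def}
A \textit{peripheral family} in $G\in\cS$ is a finite nonempty family
$\cP=\{P_1,\dots,P_r\}$ of infinite quasiconvex subgroups of infinite
index such that $P_i\cap gP_jg^{-1}$ is finite unless $i=j$ and $g\in
P_i$. An element is \textit{parabolic} if it is conjugate into some
$P_i$.
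\end{Def}

The members of $\cP$ may be replaced by conjugates. The group $G$ is
hyperbolic relative to $\cP$ \cite[Theorem 7.11]{bowditchrel}. A subgroup
is quasiconvex if and only if it is relatively quasiconvex and meets
each conjugate of each $P_i$ in a quasiconvex subgroup \cite{hruska}.
With this translation, the combination theorem of Mart\'inez-Pedroza
takes the following form.

\begin{Thm}[{\cite[Theorem 1.1]{martinez}}]\label{combination}
Let $\cP$ be a peripheral family in $G\in\cS$, let $P\in\cP$, and let
$C$ be a quasiconvex subgroup. There is a finite set $\Sigma\subset
P\setminus C$ with the following property. If $P'$ is a quasiconvex
subgroup with $C\cap P\leq P'\leq P$ and $P'\cap\Sigma=\emptyset$, then
$J=\langle C,P'\rangle$ is quasiconvex and is the amalgam $C*_{C\cap
P}P'$. Every parabolic element of infinite order in $J$ is conjugate in
$J$ into $C$ or into $P'$.
\end{Thm}

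We need two ways of enlarging a quasiconvex subgroup. In the next two
lemmas $\cP$ is a peripheral family in $G\in\cS$, the subgroup $C$ is
quasiconvex of infinite index, and $\Gamma$ is a subgroup of finite index
in $G$ which contains $C$.

\begin{Lem}\label{closing}
Given finitely many conjugates of members of $\cP$, there is a
quasiconvex subgroup $C'$ of infinite index, with $C\leq C'\leq\Gamma$,
which contains a subgroup of finite index in each of them.
\end{Lem}

\begin{proof}
By iteration it is enough to treat one conjugate $P$. Put $B=C\cap P$;
we may assume that $B$ has infinite index in $P$. By Theorem
\ref{separable}, for all deep $U$ the subgroup $P_U=B(P\cap U)$ lies in
$\Gamma$ and avoids the set $\Sigma$ of Theorem \ref{combination}. So
$C_U=\langle C,P_U\rangle=C*_BP_U$ is a quasiconvex subgroup of $\Gamma$.

It remains to get infinite index. If $C=B$, then $C_U\leq P$ and we are
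done. Otherwise choose $c\in C\setminus B$ and $p\in P_U\setminus B$,
and then a deep $U'\leq U$ with $p\notin P_{U'}$. By the normal form
theorem for $C*_BP_U$, no positive power of $cp$ belongs to $C_{U'}$.
Thus $C'=C_{U'}$ has infinite index.
\end{proof}

\begin{Lem}\label{character}
There are a quasiconvex subgroup $J$ with $C\leq J\leq\Gamma$ and an
epimorphism $\chi:J\to\mathbb{Z}$ which vanishes on $C$ and on all the
parabolic elements of $J$.
\end{Lem}

\begin{proof}
By \cite[Section 3]{amo} there is a non-parabolic element $g$ of infinite
order which is central in the maximal virtually cyclic subgroup $E(g)$
containing it. By \cite{osin}, $\cP\cup\{E(g)\}$ is a peripheral family.
If every conjugate of $g$ had a nonzero power in $C$, the limit set of
$C$ would contain a $G$-orbit, and so it would be the whole boundary.
Hence after conjugating $g$ we may assume that $B=C\cap E(g)$ is finite.

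For a suitable large $k$, the subgroup $P'=\langle g^k\rangle\times B$
lies in $\Gamma$ and satisfies the hypothesis of Theorem
\ref{combination} for $P=E(g)$. Let $J=C*_BP'$, and define $\chi$ by
$\chi(C)=0$ and $\chi(g^k)=1$. An element of infinite order in $P'$ is
not parabolic for $\cP$. So an element of $J$ which is parabolic for
$\cP$ has finite order or is conjugate in $J$ into $C$. In both cases
$\chi$ vanishes on it.
\end{proof}

\subsection{Dehn fillings}

Given a peripheral family $\cP$ and a normal subgroup $U$ of finite
index in $G$, we consider the \textit{filling}
$$
\pi_U:G\longrightarrow G_U:=G/\langle\!\langle P_1\cap U,\dots,P_r\cap
U\rangle\!\rangle.
$$
Its kernel is contained in $U$. The \textit{height} of a subgroup $H$ is
the largest number $k$ of distinct cosets $g_1H,\dots,g_kH$ such that
$\bigcap_i g_iHg_i^{-1}$ is infinite. It is zero exactly when $H$ is
finite, and it is finite when $H$ is quasiconvex \cite{gmrs}.

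\begin{Thm}\label{filling}
Let $G\in\cS$.
\begin{itemize}
\item[(i)] \textup{(Wise \cite[Theorem 12.2]{wise}; see also
\cite{agm16}.)} For any peripheral family, $G_U$ is hyperbolic and
virtually special for all deep $U$.
\item[(ii)] \textup{(Groves and Manning \cite[Section 4]{groves}.)} For
any peripheral family and any quasiconvex subgroup $J$, for all deep $U$
the subgroup $\pi_U(J)$ is quasiconvex in $G_U$, and $J\cap\ker\pi_U$ is
generated by parabolic elements.
\item[(iii)] \textup{(Agol, Groves and Manning \cite[Appendix]{agol}.)}
For any infinite quasiconvex subgroup $H$ of infinite index there is a
peripheral family such that, for all deep $U$, the height of $\pi_U(H)$
in $G_U$ is smaller than the height of $H$ in $G$.
\end{itemize}
\end{Thm}

\begin{Rem}
The sources put conditions on the kernels $N_i\triangleleft P_i$, which
here are $P_i\cap U$ and have finite index. All of them hold for deep
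$U$ by Theorem \ref{separable}. In (i), $N_i$ must lie in a prescribed
subgroup of finite index in $P_i$. In (iii), the family is the
peripheral structure induced by $H$, and the filling must be a
sufficiently long $H$-filling. For this it suffices that $N_i$ lies in a
prescribed subgroup of finite index and avoids a prescribed finite set
of nontrivial elements. In (ii), the filling must be sufficiently long
and $J$-wide. Wideness asks that $s\notin BN_i$ for finitely many pairs
$(B,s)$, where $B$ is the intersection of $P_i$ with a conjugate of $J$
and $s\in P_i\setminus B$. The conclusion in \cite{groves} is that
$\pi_U(J)$ is relatively quasiconvex and is isomorphic, by the natural
map, to the induced filling of $J$. This gives (ii), as the groups
$P_i/N_i$ are finite.
\end{Rem}

\begin{Cor}\label{infiniteindex}
Let $\cP$ be a peripheral family in $G\in\cS$, and let $C$ be
quasiconvex of infinite index. For all deep $U$, the subgroup $\pi_U(C)$
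is quasiconvex of infinite index in $G_U$.
\end{Cor}

\begin{proof}
Quasiconvexity is part of Theorem \ref{filling}(ii). Take $J$ and $\chi$
from Lemma \ref{character}, with $\Gamma=G$. By Theorem
\ref{filling}(ii) applied to $J$, the map $\chi$ induces an epimorphism
$\pi_U(J)\to\mathbb{Z}$, and $\pi_U(C)$ lies in its kernel.
\end{proof}

\section{Construction of the group}

In this section $G=\langle a,b\mid\cR\rangle$ is a quotient of $F$ given
with a finite presentation. The words in $\cR$ need not be reduced.

\subsection{Gates}

\begin{Def}
A \textit{gate} for $G$ is a finite subgraph $\Delta$ of an $F$-set,
with a marked edge $e$ labelled $a$, such that
\begin{itemize}
\item[(g1)] $\Delta-e$ is connected;
\item[(g2)] in any $F$-set containing $\Delta$, a path which has its
label in $\cR$ and traverses $e$ is a closed path in $\Delta$, and it
traverses $e$ an even number of times.
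\end{itemize}
A \textit{block} for $(G,\Delta)$ is a finite transitive $G$-set
containing three pairwise disjoint copies of $\Delta$.
\end{Def}

Traversals are counted in both directions. The base vertex of $\Delta$
is the origin $o$ of $e$.

Suppose that a $G$-set contains two disjoint copies of $\Delta$, with
marked edges $x_1\to y_1$ and $x_2\to y_2$. To \textit{splice} the two
copies means to replace these edges by $x_1\to y_2$ and $x_2\to y_1$.
The result is an $F$-set in which the two copies have become a connected
double cover $\widehat\Delta$ of $\Delta$. A path in $\widehat\Delta$
changes sheet precisely when its projection traverses $e$.

\begin{Lem}\label{splice}
Splicing any family of pairs of copies of $\Delta$ in a $G$-set, all
these copies being disjoint, produces a $G$-set. In it, a path which has
its label in $\cR$ and traverses a new edge lies in the corresponding
copy of $\widehat\Delta$.
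\end{Lem}

\begin{proof}
Let $\gamma$ be a path with label $w\in\cR$ in the new graph. If it
avoids the new edges, it is a path of the old graph, so it is closed.
Suppose that its $k$-th edge is new. Consider the path with label $w$ in
the old graph whose $k$-th edge is one of the two corresponding marked
edges. By (g2) it is a closed path in $\Delta$ whose lifts to
$\widehat\Delta$ are closed. One of these lifts has the same $k$-th edge
as $\gamma$, hence it is $\gamma$.
\end{proof}

Given a tree whose vertices have degree at most $3$, we can put a block
at each vertex and splice one pair of copies of $\Delta$ for each edge.
By (g1) and Lemma \ref{splice} we get a transitive $G$-set, which we
call an \textit{assembly}. The copies of $\Delta$ which were not used
are still contained in it.

\begin{Lem}\label{assembly}
If $(G,\Delta)$ has a block, then $G$ has exponential growth and
$G(\Delta)$ has infinite index. If there are blocks with $m$ and with
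$m+1$ points, then for each $n\geq m^2$ there is a transitive $G$-set
with $n$ points which contains $\Delta$.
\end{Lem}

\begin{proof}
The assembly of copies of one block along the $3$-regular tree has
exponential growth. The assembly along a ray is infinite and contains
$\Delta$, so $G(\Delta)$ lies in a subgroup of infinite index. Finally,
each $n\geq m^2$ is a sum of terms equal to $m$ or $m+1$, and we can
assemble the corresponding blocks along a segment.
\end{proof}

\begin{Def}
A triple $(G,\Delta,m)$ is \textit{admissible} if $G\in\cS$, the graph
$\Delta$ is a gate for some finite presentation of $G$ on $a$ and $b$,
the subgroup $G(\Delta)$ is quasiconvex, and there are blocks with $m$
and with $m+1$ points.
\end{Def}

\begin{Ex}\label{start}
Let $\Delta_0$ consist of one vertex and one loop labelled $a$. Let
$Z_n$ be the $F$-set with $n$ points on which $a$ acts trivially and $b$
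acts as an $n$-cycle. It contains $n$ disjoint copies of $\Delta_0$.
Taking $\cR=\emptyset$ and the blocks $Z_3$ and $Z_4$, we see that
$(F,\Delta_0,3)$ is admissible.
\end{Ex}

The subgroups which appear in Proposition \ref{criterion} are controlled
by the next result.

\begin{Prop}\label{window}
Let $(G,\Delta,m)$ be admissible, and let $X$ be a finite transitive
$G$-set containing $\Delta$. Then $X-e$ is connected, and $G(X-e)$ lies
in a quasiconvex subgroup of infinite index.
\end{Prop}

\begin{proof}
Connectedness follows from (g1). Splice two copies of $X$ along
$\Delta$, and call $\widehat X$ the resulting finite transitive $G$-set.
For $i=1,2$ let $Y_i$ be the union of $\widehat\Delta$ with the $i$-th
copy of $X-e$. Then
$$
\widehat X=Y_1\cup Y_2,\qquad \widehat\Delta=Y_1\cap Y_2,
$$
and all these graphs are connected. We take the first copy of $o$ as
base vertex.

Attach a disc to $\widehat X$ along each path with label in $\cR$. We
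obtain a finite cover of the presentation complex of $G$, with
fundamental group $G(\widehat X)$. By Lemma \ref{splice}, each disc is
attached inside $Y_1$ or inside $Y_2$. By van Kampen's theorem,
$G(\widehat X)$ is the pushout of the fundamental groups of the
subcomplexes carried by $Y_1$, $Y_2$ and $\widehat\Delta$. A pushout does
not change if the three groups are replaced by their images in it, so
$$
G(\widehat X)=G(Y_1)*_{G(\widehat\Delta)}G(Y_2).
$$
The group $G(\widehat\Delta)$ has index at most $2$ in $G(\Delta)$,
hence it is quasiconvex. By Theorem \ref{vertex}, $G(Y_1)$ is
quasiconvex, and it contains $G(X-e)$.

Now splice $X$ with an unused copy of $\Delta$ in an assembly along a
ray. This gives an infinite transitive $G$-set which contains a copy of
$Y_1$. Therefore $G(Y_1)$ has infinite index.
\end{proof}

\subsection{Gates and fillings}

The following proposition is the main step. What matters in it is that
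$m'$ is chosen before $U$.

\begin{Prop}\label{step}
Let $(G,\Delta,m)$ be admissible, and let $\cP=\{P_1,\dots,P_r\}$ be a
peripheral family in $G$. There are a graph $\Delta'$ and an integer
$m'>m$ such that $(G_U,\Delta',m')$ is admissible for all deep
$U\triangleleft G$.
\end{Prop}

\begin{proof}
For each $i$ fix a finite set $T_i$ of words in $a^{\pm1},b^{\pm1}$,
closed under inversion, which represents a generating set of $P_i$. Let
$D_i$ be the finite set of the words $u$ such that some word of $T_i$
has the form $vu$. Here $u$ or $v$ may be empty.

\smallskip
\textit{The new gate.} Put $C=G(\Delta)$. It is quasiconvex, and it has
infinite index by Lemma \ref{assembly}. Let $\Gamma\geq C$ be the
stabilizer of $o$ in a block. By Lemma \ref{closing} there is a
quasiconvex subgroup $C'$ of infinite index, with $C\leq C'\leq\Gamma$,
which meets $uP_iu^{-1}$ in a subgroup of finite index for all $i$ and
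all $u\in D_i$.

Since $C\leq C'$, the graph $\Delta$ maps to $G/C'$, with $o$ going to
the trivial coset. This map is injective, because its composition with
$G/C'\to G/\Gamma$ is. By the choice of $C'$, the orbits
$$
P_i\,u^{-1}o\subset G/C'\qquad(1\leq i\leq r,\ u\in D_i)
$$
are finite. Hence there is a finite connected subgraph $\Delta'$ of
$G/C'$ which contains
\begin{itemize}
\item the graph $\Delta$;
\item for all $i$ and all $u\in D_i$, every path with label in $T_i$
which starts in $P_iu^{-1}o$;
\item closed paths at $o$ whose labels generate $C'$.
\end{itemize}
Then $G(\Delta')=C'$. We keep $e$ as the marked edge. Its ends are
joined in $\Delta-e$, so $\Delta'-e$ is connected.

\smallskip
\textit{The new blocks.} By Theorem \ref{separable} there is a subgroup
$\Gamma'\geq C'$ of finite index such that $\Delta'$ embeds in
$G/\Gamma'$. Lemma \ref{character} gives a quasiconvex subgroup $J$ with
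$C'\leq J\leq\Gamma'$ and an epimorphism $\chi:J\to\mathbb{Z}$ which
vanishes on $C'$. Let $J_0=\chi^{-1}(4\mathbb{Z})$. The graph $\Delta'$
embeds in $G/J$, and $G/J_0\to G/J$ is a regular cover of degree $4$.
Since $G(\Delta')\leq J_0$, the preimage of $\Delta'$ consists of four
disjoint copies of $\Delta'$. By Theorem \ref{separable} applied to
$J_0$, some finite transitive $G$-set $X$ contains four disjoint copies
of $\Delta'$.

Splice the copy of $\Delta$ inside the fourth one with a copy of
$\Delta$ in an old block with $m$ points, or with $m+1$ points. We get
two transitive $G$-sets $B$ and $B'$, with
$$
m':=|X|+m\qquad\text{and}\qquad m'+1
$$
points, each containing three disjoint copies of $\Delta'$. Let
$\widehat B$ be the finite $G$-set obtained by splicing two copies of $B$
along the copy of $\Delta$ inside the first copy of $\Delta'$.

\smallskip
\textit{The filling.} Take $U$ deep enough to act trivially on $B$, $B'$
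and $\widehat B$, and to satisfy Theorem \ref{filling}(i), and Theorem
\ref{filling}(ii) for $C'$. Then $G_U$ is hyperbolic and virtually
special, $B$ and $B'$ are $G_U$-sets, and $G_U(\Delta')=\pi_U(C')$ is
quasiconvex. We present $G_U$ by adding to $\cR$, for each $i$, finitely
many generators of $P_i\cap U$, written as concatenations of words of
$T_i$.

Let us check (g2) for $\Delta'$. For the old relators it is inherited
from $\Delta$. Let $w$ be a new relator, made of words of $T_i$, and let
$\gamma$ be a path with label $w$ which traverses $e$, in some $F$-set
containing $\Delta'$. Cut $\gamma$ into the subpaths corresponding to
these words. One of them passes through $o$, so it is one of the paths
of $\Delta'$ with label in $T_i$ which start at $u^{-1}o$, for some $u\in
D_i$. Both its ends lie in $P_iu^{-1}o$. Proceeding forwards and
backwards from this subpath, we find that all of $\gamma$ lies in
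$\Delta'$. We can thus regard $\gamma$ as a path in $B$. Since $w$
represents an element of $U$, the path $\gamma$ is closed, and so are
its lifts to $\widehat B$. Therefore $\gamma$ traverses $e$ an even
number of times.

We have shown that $\Delta'$ is a gate for $G_U$, with blocks $B$ and
$B'$. By Lemma \ref{assembly}, $G_U$ is non-elementary, so
$G_U\in\cS$.
\end{proof}

\subsection{The limit group}

\begin{proof}[Proof of Theorem \ref{thmA}]
Enumerate the elements of $F$ as $g_0,g_1,\dots$. We construct admissible
triples $(G_j,\Delta_j,m_j)$ and epimorphisms $G_j\to G_{j+1}$. Each
$G_j$ comes with a finite ordered list of quasiconvex subgroups of
infinite index. We start from the triple of Example \ref{start} and the
empty list. Stage $j$ has four steps.

\begin{itemize}
\item[(1)] If all the subgroups in the list are finite, append an
infinite cyclic subgroup of $G_j$. Let $H$ be the first infinite
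subgroup in the list, and let $\cP$ be the peripheral family given by
Theorem \ref{filling}(iii) for $H$.

\item[(2)] Let $\Delta_{j+1}$ and $m_{j+1}>m_j$ be given by Proposition
\ref{step} for $\cP$.

\item[(3)] For each $n<m_{j+1}^2$ which was not treated at an earlier
stage, choose a transitive $G_j$-set $X_n$ with $n$ points containing
$\Delta_j$, and let $e_n$ be its marked edge. For $j=0$ we take
$X_n=Z_n$. For $j\geq1$ we have $n\geq m_j^2$, and we use Lemma
\ref{assembly}. By Proposition \ref{window}, $G_j(X_n-e_n)$ lies in a
quasiconvex subgroup of infinite index. Append these finitely many
subgroups to the list, together with the subgroup generated by the image
of $g_j$.

\item[(4)] Choose a deep $U_j\triangleleft G_j$, put
$G_{j+1}=(G_j)_{U_j}$, and replace each subgroup in the list by its
image. By Proposition \ref{step}, Corollary \ref{infiniteindex} and
Theorem \ref{filling}(iii), we can arrange that
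$(G_{j+1},\Delta_{j+1},m_{j+1})$ is admissible, that the subgroups in the
list remain quasiconvex of infinite index, and that the height of $H$
decreases. We also require that $U_j$ has index at least $j$ and, if
$j\geq1$, that it lies in the image of $U_{j-1}$.
\end{itemize}

New subgroups enter only at the end of the list. So the subgroup chosen
in (1) is chosen again at the following stages until it becomes finite,
and this happens after finitely many stages because its height
decreases each time. By induction on the position in the list, every
subgroup which is ever listed becomes finite.

Let $G_\infty$ be the direct limit of the groups $G_j$. By what we have
just said, it is a torsion group, and $G_\infty(X_n-e_n)$ is finite for
every $n\geq1$. The kernel of $G_j\to G_{j+1}$ lies in $U_j$. By the last
requirement in (4), the finite group $G_j/U_j$ is therefore a quotient
of $G_\infty$, and it has order at least $j$. It follows that the largest
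residually finite quotient $G$ of $G_\infty$ is infinite.

Let $Q$ be any infinite quotient of $G$. As $a$ and $b$ have finite
order, $V=K+Ka+Kb$ is a frame of $KQ$. All the groups $Q(X_n-e_n)$ are
finite. By Proposition \ref{criterion} and Lemma \ref{average}, for every
$n$ there is a subspace $W\subset KQ$ with $|W|=n$ and
$|\partial_V(W)|=1$. Together with \eqref{positive} this gives
$I_*(n;KQ,V)=1$. The values of $F_*$ and $\Ld$ follow from the
definitions.
\end{proof}

\begin{Ques}
Is there an infinite finitely generated simple group whose algebra has
bounded isoperimetric profile? Is a finitely presented group whose
algebra has bounded profile virtually cyclic?
\end{Ques}

\section{Relations with growth}

In this section $G$ is an infinite group with a finite symmetric
generating set $S$, and $V=K+KS$. Replacing $V$ by another frame changes
the dimensions of boundaries only by bounded factors (see
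\cite[Section 1.1]{dadderio}).

\subsection{Orderable sections}

The argument with leading terms of \cite[Section 3]{gromov} applies to
the orderable sections of an arbitrary group.

\begin{Prop}\label{section}
Let $L$ be a finitely generated subgroup of $G$, and let $\Lambda=L/M$ be
a left orderable quotient of $L$, with growth function $\beta$. There is
$c>0$ such that every nonzero finite dimensional subspace $W$ of $KG$
satisfies
$$
2|W|\geq\beta\bigl(c\,|W|/|\partial_V(W)|\bigr).
$$
\end{Prop}

\begin{proof}
Let $T$ be a finite symmetric generating set of $L$ containing $1$, and
use its image to define $\beta$. If $g$ has length $\ell$ in $S$, then
$|(gW+W)/W|\leq\ell\,|\partial_V(W)|$. So
$|TW|-|W|\leq c_1|\partial_V(W)|$ for a constant $c_1>0$.

The group $\Lambda$ acts freely on the left on the set $\Theta$ of the
cosets $Mg$. Ordering the set of orbits arbitrarily, and each orbit by a
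left order of $\Lambda$, we get an invariant total order on $\Theta$.
Let $A_{\leq\theta}$ and $A_{<\theta}$ be the subspaces of $KG$ spanned
by the elements of the cosets $\leq\theta$ and $<\theta$, and put
$$
\mu_W(\theta)=|W\cap A_{\leq\theta}|-|W\cap A_{<\theta}|.
$$
Then $\sum_\theta\mu_W(\theta)=|W|$, the function $\mu_W$ increases with
$W$, and $\mu_{tW}(t\theta)=\mu_W(\theta)$ for $t\in L$. Hence the sets
$\Omega_k=\{\theta:\mu_W(\theta)\geq k\}$, $k\geq1$, satisfy
$$
\sum_k|\Omega_k|=|W|,\qquad\sum_k|T\Omega_k|\leq|TW|.
$$
Splitting them along the orbits, we find a nonempty set
$\Omega\subset\Lambda$ with
$$
|\Omega|\leq|W|\qquad\text{and}\qquad
\frac{|T\Omega\setminus\Omega|}{|\Omega|}\leq
c_1\frac{|\partial_V(W)|}{|W|}.
$$
We finish as in \cite{csc}. If $\beta(\rho)\geq2|\Omega|$, then by
averaging some $g$ of length at most $\rho$ has
$|g\Omega\setminus\Omega|\geq|\Omega|/2$. On the other hand
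$|g\Omega\setminus\Omega|\leq\rho\,|T\Omega\setminus\Omega|$, and so
$\rho\geq|W|/(2c_1|\partial_V(W)|)$. The claim follows with
$c=1/(3c_1)$.
\end{proof}

\begin{Cor}\label{sections}
If $\Ld KG<d<\infty$, then every left orderable quotient of a finitely
generated subgroup of $G$ is virtually nilpotent, of Hirsch length at
most $d$.
\end{Cor}

\begin{proof}
By the definition of $\Ld$, there are subspaces $W$ for which
$\rho=|W|/|\partial_V(W)|$ is arbitrarily large and $|W|\leq\rho^d$. So
$\beta(c\rho)\leq2\rho^d$ for arbitrarily large $\rho$. Gromov's theorem
holds under this hypothesis \cite{dries}, so the quotient is virtually
nilpotent. Its degree of growth is at most $d$, and this degree bounds
the Hirsch length \cite{bass}.
\end{proof}

\subsection{Elementary amenable and linear groups}

The Hirsch length $h$ of elementary amenable groups is additive in
extensions, and it is the supremum of its values on the finitely
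generated subgroups. We use the following structure theorem
\cite{hillman,wehrfritz}. If $h(\Gamma)<\infty$, then the quotient of
$\Gamma$ by its largest locally finite normal subgroup has a subgroup of
finite index which admits a finite subnormal series with torsion-free
abelian factors. Such a subgroup is left orderable.

\begin{proof}[Proof of Theorem \ref{thmB}]
(ii)$\Rightarrow$(i). If $F_*(n;KG,V)\leq c\,n^d$, there are subspaces of
arbitrarily large dimension with $|\partial_V(W)|\leq
c^{1/d}|W|^{1-1/d}$. Hence $\Ld KG\leq d$.

(i)$\Rightarrow$(iii). Fix a real number $d>\Ld KG$. By Corollary
\ref{sections}, $G$ has no nonabelian free subgroup. If $G$ is linear, it
is then virtually solvable \cite{tits}, so in both cases $G$ is
elementary amenable. We show that each finitely generated subgroup
$\Gamma\leq G$ is an extension of a locally finite group by a virtually
nilpotent group, and that $h(\Gamma)\leq d$.

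We argue by transfinite induction along the usual hierarchy of
elementary amenable groups. If $\Gamma$ is not trivial, it has a normal
subgroup $N$ such that $\Gamma/N$ is virtually abelian and the finitely
generated subgroups of $N$ lie lower in the hierarchy. By induction
$h(N)\leq d$, so $h(\Gamma)<\infty$. The structure theorem and Corollary
\ref{sections} now give the claim for $\Gamma$.

(iii)$\Rightarrow$(ii). Let $d\geq1$ be the degree of growth of $G/N$.
Its growth function lies between two positive multiples of $\rho^d$
\cite{bass}. So for each integer $\rho\geq1$ some ball $\Omega\subset
G/N$, of radius between $\rho$ and $2\rho$, satisfies $|\Omega|\leq
c\rho^d$ and $|S\Omega\setminus\Omega|\leq c|\Omega|/\rho$, with $c$
independent of $\rho$. Choose representatives $g_x$ for the cosets $x\in
G/N$. The elements $g_{sx}^{-1}sg_x$, with $s\in S$ and $x\in\Omega$,
generate a finite subgroup $H$ of $N$. The set $\{g_xH:x\in\Omega\}$ and
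its boundary in $G/H$ have the same cardinalities as $\Omega$ and its
boundary. By Lemma \ref{average}, $F_*(n;KG,V)\leq c'n^d$.

For the last statement, $G/N$ has a torsion-free nilpotent subgroup of
finite index. It is left orderable, it has degree of growth $d$, and its
preimage in $G$ is finitely generated. Proposition \ref{section} gives
$|W|\geq c''(|W|/|\partial_V(W)|)^d$ for all $W\neq0$. Therefore
$F_*(n;KG,V)\geq c''n^d$ and $\Ld KG\geq d$. The opposite inequalities
were proved above.
\end{proof}

The proof of Theorem \ref{thmA} depends on finite subgroups, and it says
nothing about the following case.

\begin{Ques}
Is a finitely generated torsion-free group with $\Ld KG<\infty$ virtually
nilpotent?
\end{Ques}

\end{document}
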